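\documentclass{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{amsmath}
\usepackage{amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\newtheorem*{mainintro}{Theorem \ref{t:main}}
\newtheorem*{corintro}{Corollary \ref{c:main}}
\newtheorem*{countintro}{Theorem \ref{t:count}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\inter}{int}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
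\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}

\title[Finite cuts of Brownian motion in space]{Finite cuts and the topological Hausdorff dimension of three-dimensional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract} Balka, Buczolich and Elekes defined the topological Hausdorff dimension in order to describe the level sets of generic continuous functions, and they asked for its value on the range of Brownian motion in $\R^3$. We prove that this value is almost surely $1$.

In fact, we show that the range is a regular curve in the sense of Menger: it can be cut into arbitrarily small pieces by removing finitely many points. In particular, it contains no topological copy of the Sierpi\'nski carpet or of the Menger sponge. The same holds for every finite union of independent Brownian paths.

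We also determine the cost of cutting. The least number of points whose removal breaks the range up to time $1$ into pieces of diameter at most $\varepsilon$ is almost surely asymptotic to $\gamma\varepsilon^{-2}$, where $\gamma\in(0,\infty)$ is a constant.

The proof shows that a connection which no finite set can cut would survive a random deletion of small parts of the path. This is then ruled out by a comparison with the Gaussian free field.
\end{abstract}

\maketitle

\section{Introduction}

We write $\dim_H X$ and $\dim_t X$ for the Hausdorff dimension and the topological dimension of a metric space $X$, both being $-1$ if $X=\emptyset$. Throughout the paper $W$ is a standard Brownian motion in $\R^3$ started at the origin, and $W[s,t]$ is the image of the interval $[s,t]$.

\bigskip

In dimension four and higher a Brownian path is an arc. In $\R^3$ it meets itself in every time interval, and the topology of its range is far less clear. Burdzy \cite{Bu} discovered that the range has weak spots.

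\begin{theorem}[Burdzy] \label{t:Burdzy} Almost surely there is a $t\in(0,1)$ with $W[0,t)\cap W(t,1]=\emptyset$.
\end{theorem}

Lawler \cite{La} expressed the Hausdorff dimension of the set of these cut times by an intersection exponent. Fargason \cite{Fa} and Shiraishi \cite{Sh} studied the smallest dimension of a curve joining the two ends of the path inside the range. These results do not tell us whether the range can be cut at a \emph{prescribed} place, where many strands of the path may be entangled. The size of the sets needed to cut a space everywhere is measured by the following notion of Balka, Buczolich and Elekes \cite{BBE}.

\begin{definition} The \emph{topological Hausdorff dimension} $\dim_{tH}X$ of a non-empty metric space $X$ is the infimum of the numbers $d$ for which $X$ has a basis $\mathcal{U}$ with $\dim_H\partial U\leq d-1$ for all $U\in\mathcal{U}$. We put $\dim_{tH}\emptyset=-1$.
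\end{definition}

If $\dim_H\partial U$ is replaced here by $\dim_{t^{n-1}H}\partial U$, starting from $\dim_{t^0H}=\dim_H$, we obtain the inductive topological Hausdorff dimensions $\dim_{t^nH}$. They were proposed by Darji and Elekes and investigated by Balka \cite{B}, who showed that
\begin{equation} \label{eq:dims} \dim_t X\leq \dim_{t^nH}X\leq \dim_{tH}X\leq \dim_H X \qquad (n\geq 1). \end{equation}
Their significance comes from the next theorem, proved in \cite{BBE} for $n=1$ and in \cite{B} for all $n$. The word generic refers to Baire category.

\begin{theorem}[Balka, Buczolich, Elekes; Balka] \label{t:fibers} Let $K$ be a compact metric space with $\dim_t K\geq n\geq 1$. Then the generic continuous map $f\colon K\to\R^n$ satisfies
$$\sup_{y\in\R^n}\dim_H f^{-1}(y)=\dim_{t^nH}K-n.$$
\end{theorem}

In \cite{BBE} the topological Hausdorff dimension was computed for several classical fractals, and for the range of Brownian motion in $\R^d$ when $d\neq 2,3$. The two remaining cases were singled out there as the most intriguing open problems of that paper.

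\begin{problem}[Balka, Buczolich, Elekes] \label{p:BBE} What is the almost sure topological Hausdorff dimension of the range of Brownian motion in $\R^d$ for $d=2$ and for $d=3$?
\end{problem}

We solve this problem for $d=3$, where \eqref{eq:dims} only says that the answer lies in $[1,2]$. Our method relies on transience, and we do not consider the planar case.

A metric space is \emph{rim-finite} if it has a basis of open sets with finite boundaries. Rim-finite continua are the \emph{regular curves} of Menger. The Sierpi\'nski triangle is an example, while the Sierpi\'nski carpet is not.

\begin{mainintro}[Main Theorem, simplified version] Almost surely $W[0,1]$ is a regular curve. In particular,
$$\dim_{tH}W[0,1]=1.$$
\end{mainintro}

\begin{corintro} Almost surely $K=W[0,1]$ has the following properties.
\begin{enumerate}[(i)]
\item $\dim_{t^nH}K=1$ for all $n\geq 1$, and all non-empty level sets of the generic continuous function $f\colon K\to\R$ have Hausdorff dimension $0$.
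\item For every $\varepsilon>0$, every family of pairwise disjoint connected subsets of $K$ of diameter greater than $\varepsilon$ is finite. Thus $K$ contains no homeomorphic copy of the Sierpi\'nski carpet or of the Menger sponge.
\end{enumerate}
\end{corintro}

Adding more strands does not help: every finite union of independent Brownian paths is rim-finite, see Theorem~\ref{t:union}. Moreover, we can count the points to be removed. For a compact set $K$ let $\nu(K,\varepsilon)$ be the least cardinality of a set $F\subseteq K$ such that all components of $K\setminus F$ have diameter at most $\varepsilon$.

\begin{countintro} There is a constant $\gamma\in(0,\infty)$ such that almost surely and in $L^1$
$$\lim_{\varepsilon\to 0}\varepsilon^2\,\nu(W[0,1],\varepsilon)=\gamma.$$
\end{countintro}

A direct construction of finite cuts meets the following obstacle. If the path is cut at a typical time, its two halves still intersect at infinitely many scales. Each of these intersections calls for further cuts, and there is no small parameter which would make this process stop. We argue indirectly instead.

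Section~\ref{s:prelim} collects the known results that we use, and Section~\ref{s:cuts} contains the basic properties of cuts across a spherical shell.

In Section~\ref{s:obst} we prove that if a shell cannot be cut at finitely many points, then the range still crosses it after the removal of many small random balls. For this we resample the path around the balls, in a way which preserves its law and its connections but tends to create finite cuts.

In Section~\ref{s:walk} we prove the opposite for the simple random walk: deleting a polynomially small proportion of its pieces destroys all long connections, even if short jumps between pieces are allowed. This section builds on the relation between random walks and the Gaussian free field found by Lupu \cite{Lu}, in the form given by Lupu and Werner \cite{LW}.

In Section~\ref{s:main} a strong approximation brings these two results together and yields the Main Theorem. In Section~\ref{s:end} we treat several paths, show that the size of a minimal cut has finite moments, and prove Theorem~\ref{t:count}.

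\section{Preliminaries} \label{s:prelim}

The closed and open balls in $\R^3$ are denoted by $B(x,r)$ and $U(x,r)$. We write $\#X$ for the cardinality of $X$, and $a_+=\max\{a,0\}$. A \emph{continuum} is a non-empty compact connected set. The letters $c,C$ denote positive finite constants which may change from line to line. The events in this paper belong to the $\sigma$-algebra generated by the analytic sets, and we complete our measures without further mention.

For the first part of the next theorem see \cite[Thm.~5.2]{Na}, and for the second see \cite[Thm.~VII~2, Thm.~IV~4 and its Corollary~1]{HW}.

\begin{theorem} \label{t:top}
\begin{enumerate}[(i)]
\item Let $X,Y$ be closed subsets of a compact metric space $K$. If no component of $K$ meets both of them, then $K$ is the union of two disjoint closed sets containing $X$ and $Y$, respectively.
\item If $O\subseteq\R^3$ is open and connected, and $K$ is closed with zero $2$-dimensional Hausdorff measure, then $O\setminus K$ is connected.
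\end{enumerate}
\end{theorem}

Let $\cR=W[0,\infty)$. We use the following classical facts, see \cite{MP}. Almost surely $|W(t)|\to\infty$, so $\cR$ is closed. Almost surely $\cR$ has zero $2$-dimensional Hausdorff measure, no point is visited three times, and a given point is not visited at any positive time. A Brownian bridge stays with positive probability in any connected open set that contains its endpoints.

Let $S$ be the simple random walk on $\Z^3$, started at the origin unless stated otherwise. Its transition probabilities and Green function are $p_t(x,y)$ and $G(x,y)$. The facts below can be found in \cite{LL}. The function $G(x,y)$ is comparable to $(1+|x-y|)^{-1}$. For a finite set $Q\subseteq\Z^3$ and $y\in Q$ let $e_Q(y)$ be the probability that the walk from $y$ never returns to $Q$, and let $\capa Q=\sum_{y\in Q}e_Q(y)$. For $x\in\Z^3$ and not necessarily distinct $x_1,\dots,x_k\in Q$ we have
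\begin{equation} \label{eq:cap} \PP_x(S \textrm{ hits } Q)=\sum_{y\in Q}G(x,y)e_Q(y), \qquad \capa Q\geq \frac{k^2}{\sum_{i,j}G(x_i,x_j)}. \end{equation}
If $Q$ is connected in the lattice and $\diam Q\geq D\geq 2$, then choosing the $x_i$ on consecutive parallel lattice planes gives
\begin{equation} \label{eq:capD} \capa Q\geq cD/\log D. \end{equation}
For $u,\rho\geq 1$ and $x\in \R^3$ we have
\begin{equation} \label{eq:tails} \PP\bigl(|S_t|>u\sqrt t\bigr)\leq Ce^{-cu^2}, \qquad \PP\bigl(\#\{t: S_t\in B(x,\rho)\}>u\rho^2\bigr)\leq Ce^{-cu}. \end{equation}
The local limit theorem states that as $t\to\infty$, uniformly in the points $x$ with $|x|\leq t^{3/5}$ and $p_t(0,x)>0$,
\begin{equation} \label{eq:lclt} p_t(0,x)=(2+o(1))\left(\frac{3}{2\pi t}\right)^{3/2}\exp\left(-\frac{3|x|^2}{2t}\right). \end{equation}
The next theorem is a weak form of the Koml\'os--Major--Tusn\'ady approximation, see \cite[Thm.~7.1.1]{LL}.

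\begin{theorem} \label{t:KMT} For every $M\geq 2$ one can couple $S$ and $W$ such that with probability at least $1-C/M$ we have $|S_{\lfloor t\rfloor}-W(t/3)|\leq C\log M$ for all $t\in[0,M]$.
\end{theorem}

Finally, we need an inequality of Anderson \cite{An}.

\begin{theorem}[Anderson] \label{t:Anderson} Let $\chi$ be a centered Gaussian vector in $\R^k$ and let $f\colon\R^k\to[0,1]$ be even and log-concave. Then $\EE f(\chi+v)\leq\EE f(\chi)$ for all $v\in\R^k$.
\end{theorem}

\section{Basic properties of cuts} \label{s:cuts}

\begin{definition} A \emph{shell} is a set $A=A(x,a,b)=B(x,b)\setminus U(x,a)$ with $0<a<b$. A set \emph{crosses} $A$ if it meets both $B(x,a)$ and $\R^3\setminus U(x,b)$. A \emph{splitting} of a closed set $K\subseteq\R^3$ along $A$ is a pair of closed sets $K^-,K^+$ such that
$$K=K^-\cup K^+,\qquad K^-\subseteq U(x,b),\qquad K^+\cap B(x,a)=\emptyset.$$
Let $\cut(K,A)\in\N\cup\{\infty\}$ be the minimum of $\#(K^-\cap K^+)$ over all splittings.
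\end{definition}

\begin{fact} \label{f:cut} Let $K,L$ be closed sets and let $A$ be a shell.
\begin{enumerate}[(i)]
\item If $K\cap A\subseteq L$ then $\cut(K,A)\leq\cut(L,A)$.
\item If $K^-,K^+$ is a splitting of $K$ along $A$, then every connected subset of $K$ crossing $A$ meets $K^-\cap K^+$.
\end{enumerate}
\end{fact}

\begin{proof} A splitting $L^-,L^+$ of $L$ gives the splitting of $K$ formed by $K\cap(L^-\cup B(x,a))$ and $(K\cap L^+)\cup(K\setminus U(x,b))$. These sets meet only in points of $L^-\cap L^+$, which proves (i). A set crossing $A$ is contained in neither $K^-$ nor $K^+$, which proves (ii).
\end{proof}

Cuts across small shells can be assembled into a cut across a large one.

\begin{lemma} \label{l:glue} Let $K$ be closed, let $A=A(x,a,b)$, and let $A_i=A(x_i,a_i,b_i)$ be finitely many shells of diameter less than $b-a$. If no continuum in $(K\cap A)\setminus\bigcup_i B(x_i,a_i)$ crosses $A$, then
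$$\cut(K,A)\leq\sum_i\cut(K,A_i).$$
\end{lemma}

\begin{proof} By Fact~\ref{f:cut} we may assume that $K\subseteq A$. Take an optimal splitting $K_i^-,K_i^+$ of $K$ along each $A_i$, and put
$$K^*=K\cap\bigcap_i K_i^+,\qquad L_i=K_i^-\cap\bigcap_{j<i}K_j^+.$$
These compact sets cover $K$, and any two of them meet only in points of the set $F=\bigcup_i(K_i^-\cap K_i^+)$. No component of $K^*$ crosses $A$, so by Theorem~\ref{t:top} the set $K^*$ has a splitting along $A$ into two disjoint sets. No $L_i$ crosses $A$, since its diameter is too small. Hence each $L_i$ can be added to one of these two sets so that we get a splitting of $K$ along $A$. Its two members meet only in points of $F$.
\end{proof}

The next lemma places a cut point where we want it. A similar use of polygonal routes appears in \cite{CLSX}.

\begin{lemma} \label{l:gate} Let $O_1,O_2\subseteq\R^3$ be intersecting connected open sets, and let $\beta$ be a Brownian bridge on $[0,T]$ from $y\in O_1$ to $z\in O_2$, where $y\neq z$. With positive probability there is a $t\in(0,T)$ such that
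$$\beta[0,t]\subseteq O_1,\qquad \beta[t,T]\subseteq O_2,\qquad \beta[0,t]\cap\beta[t,T]=\{\beta(t)\}.$$
\end{lemma}

\begin{proof} Choose an open ball $U\subseteq(O_1\cap O_2)\setminus\{y,z\}$ and a short interval $[u,v]\subseteq(0,T)$. On $[u,v]$ the law of $\beta$ is equivalent to that of a Brownian motion whose starting point has a positive density. By Theorem~\ref{t:Burdzy}, with positive probability $\beta[u,v]$ is a subset of $U$ of zero $2$-dimensional measure, and $\beta[u,t]\cap\beta[t,v]=\{\beta(t)\}$ for some $t\in(u,v)$ with $\beta(t)\notin\{\beta(u),\beta(v)\}$. Condition on such a path on $[u,v]$.

By Theorem~\ref{t:top} there is a polygonal path $\pi_1$ from $y$ to $\beta(u)$ in $O_1\setminus(\beta[t,v]\cup\{z\})$. By the same theorem there is a polygonal path $\pi_2$ from $\beta(v)$ to $z$ in $O_2\setminus(\beta[u,t]\cup\pi_1)$. The two remaining parts of $\beta$ are independent bridges, so with positive probability they stay in prescribed small neighborhoods of $\pi_1$ and $\pi_2$. Then $t$ is as required.
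\end{proof}

\section{Infinite cuts and random obstacles} \label{s:obst}

In this section we fix a shell $A=A(x,a,b)$ and a number $\eta\in(0,1)$, and we set $\delta=(b-a)/5$.

\begin{definition} \label{d:obst} Let $r\in(0,1)$. \emph{Select} each point of $r\Z^3$ with probability $r^\eta$, independently of each other and of $W$. The balls $B(z,r)$ around the selected points are the \emph{obstacles}. Let $\mathcal{C}_r$ be the event that some continuum in $\cR\cap B(x,b+\delta)$ crosses $A(x,a+\delta,b-\delta)$ and misses all obstacles.
\end{definition}

Our aim is the following result.

\begin{theorem} \label{t:obst} $\PP(\cut(\cR,A)=\infty)\leq\liminf_{r\to0}\PP(\mathcal{C}_r)$.
\end{theorem}

\subsection{Visits to a shell}

\begin{notation} A \emph{standard shell} is a shell of the form $E=A(y,\rho,32\rho)$. It contains the shells
$$E'=A(y,2\rho,16\rho)\quad\textrm{and}\quad E''=A(y,4\rho,8\rho).$$
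Assume that $0\notin E$. The first \emph{visit} of $W$ to $E$ is the part of the path from the first hit of $E'$ to the next hit of $\partial E$. The further visits are defined in the same way, each after the end of the previous one. There are finitely many visits, and they account for all the time spent in $E'$. After a translation and a Brownian scaling which make $y=0$ and $\rho=1$, and after shifting the starting times to $0$, they form a finite, possibly empty, sequence of paths $g(E)=(g_1,\dots,g_k)$.

For $y=0$ and $\rho=1$ let $\mu$ be the law of a Brownian motion started according to the normalized area on $\partial E'$ and stopped on $\partial E$. The sum of the product measures $\mu^k$ $(k\geq 0)$ is a measure $\mu_*$ on finite sequences of paths. For such a sequence $g$ let $\cut g=\cut(K,E'')$, where $K$ is the union of the ranges of its members.
\end{notation}

By Fact~\ref{f:cut} we have $\cut g(E)=\cut(\cR,E'')$ for every standard shell $E$ with $0\notin E$. The following lemma turns almost sure finiteness into a uniform bound at one of many scales.

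\begin{lemma} \label{l:scale} Let $Z$ be a measurable function of finite sequences of paths such that $Z<\infty$ holds $\mu_*$-almost everywhere, and let $q\in(0,1)$. Then there is a $t\in[1,\infty)$ with the following property. Let $y\in\R^3$, $\rho>0$, $J\geq4$, and consider the disjoint standard shells
$$E_j(y,\rho)=A(y,2\cdot64^{j-1}\rho,64^j\rho)\qquad(1\leq j\leq J).$$
With probability at least $1-q^J$ one of these shells, say $E$, satisfies $0\notin E$ and $Z(g(E))\leq t$.
\end{lemma}

\begin{proof} Write $E_j=E_j(y,\rho)$. At most one of these shells contains the origin, and we discard it. Let $k_j$ be the number of visits to $E_j$.

The indices $i\in\Z$ of the successive distinct spheres $\partial B(y,2^i\rho)$ hit by $W$ form a random walk which steps up with probability $2/3$ and down with probability $1/3$. Different visits begin at different steps of this walk, with indices in $[1,6J]$. By Hoeffding's inequality, the probability that the walk is in $[1,6J]$ exactly $n\geq36J$ steps after its first entrance is at most $e^{-n/72}$. Thus there is an integer $L=L(q)$ such that
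\begin{equation} \label{eq:visits} \PP\Bigl(\sum_j k_j>LJ\Bigr)\leq q^J/2. \end{equation}

Fix a set $I$ of indices and the values of $k_j$ for $j\in I$. As the shells are concentric, there are at most $3^{\sum_{j\in I}k_j}$ possible chronological orders of the visits to them. By the formula for the Poisson kernel, the hitting distribution of $E_j'$ from any point outside $\inter E_j$ is at most $C$ times the normalized area on $\partial E_j'$. We apply the strong Markov property separately for each order. It shows that, on the event that the numbers of visits are the fixed ones,
\begin{equation} \label{eq:dom} \textrm{the law of } (g(E_j))_{j\in I} \textrm{ is at most } \bigotimes_{j\in I}C^{k_j}\mu^{k_j}, \end{equation}
with an absolute constant $C$.

If $\sum_jk_j\leq LJ$ then at least $J/2$ of the remaining indices satisfy $k_j\leq4L$. Let $\theta(t)=\sum_{k\leq4L}C^k\mu^k(Z>t)$, which tends to $0$ as $t\to\infty$. Once $\theta(t)\leq 1$, \eqref{eq:visits} and \eqref{eq:dom} show that the conclusion fails with probability at most $q^J/2+2^J\theta(t)^{J/2}$. For large $t$ this is at most $q^J$ for all $J\geq 4$.
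\end{proof}

\subsection{Resampling without changing the connections}

\begin{definition} A \emph{core} of a visit is a time interval from a hit of $E''$ to the next hit of $\partial E'$. Like the visits, the cores are defined successively. The \emph{outline} $\Phi(g)$ of a sequence $g=(g_1,\dots,g_k)$ consists of the following data:
\begin{enumerate}[(i)]
\item the lifetime and the cores of each $g_i$;
\item the values of each $g_i$ outside the interiors of its cores;
\item the set of pairs $(i,j)$ for which the ranges of $g_i$ and $g_j$ intersect.
\end{enumerate}
Let $\Pi(g,\cdot)$ be a regular conditional distribution of $\mu^k$ given that the outline is $\Phi(g)$, and let
$$\sigma(g)=\Pi\bigl(g,\{\widetilde g:\cut\widetilde g<\infty\}\bigr).$$
\end{definition}

\begin{lemma} \label{l:positive} $\sigma>0$ holds $\mu_*$-almost everywhere.
\end{lemma}

\begin{proof} Fix $k$, and realize $g$ with law $\mu^k$ by stopping $k$ independent Brownian motions on $\partial E$, where $E=A(0,1,32)$. Let $\mathcal{I}$ be a choice, for each motion, of finitely many non-overlapping closed time intervals with rational endpoints. Resample the bridges on these intervals, and denote the resulting sequence of stopped paths by $g^{\mathcal I}$. It also has law $\mu^k$.

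The event $\{\sigma=0\}$ depends only on the outline, and its intersection with $\{\cut<\infty\}$ is $\mu^k$-null. There are only countably many choices of $\mathcal{I}$. Hence it is enough to find, for almost every realization of the motions, an $\mathcal{I}$ such that with positive conditional probability
\begin{equation} \label{eq:goal} \Phi(g^{\mathcal I})=\Phi(g)\quad\textrm{and}\quad\cut g^{\mathcal I}<\infty. \end{equation}

For every intersecting pair $g_i,g_j$ choose a common point. Take a sphere $\Sigma=\partial B(0,u)$ with $4<u<8$ which contains neither a chosen point nor the position of a path at a rational time. Let $\xi>0$ be so small that $10\xi$ is less than the distance of $\Sigma$ from $\partial E''$ and from the chosen points, and less than the distance between any two disjoint paths $g_i,g_j$. Let $n$ be large, and let $\mathcal{I}$ consist of the intervals $[l/n,(l+1)/n]$ on which the stopped path in question meets $\Sigma$. Then the part of the path belonging to $I\in\mathcal{I}$ lies in an open ball $U_I$ of radius $\xi$ centered on $\Sigma$, and its endpoints are not on $\Sigma$. The remaining parts of the paths form a compact set disjoint from $\Sigma$. Let $H^-$ and $H^+$ be its portions inside and outside $\Sigma$.

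If every new bridge stays in its ball $U_I$, then the outline does not change. Indeed, all changes take place in $\inter E''$, the chosen points remain on their paths, and disjoint paths remain disjoint.

Both the inner and the outer part of $U_I\setminus\Sigma$ are connected. So we can join the two endpoints belonging to $I$ by a curve $\pi_I\subseteq U_I$ which misses $\Sigma$ if they are on the same side of $\Sigma$, and meets $\Sigma$ exactly once otherwise. We choose the meeting points to be distinct for distinct $I$. Let $\pi_I^-$ and $\pi_I^+$ be the closed inner and outer parts of $\pi_I$, one of which may be empty. Take connected open neighborhoods $O_I^\pm\subseteq U_I$ of $\pi_I^\pm$, empty if $\pi_I^\pm$ is, so thin that
$$O_I^-\cap H^+=O_I^+\cap H^-=O_I^-\cap O_{I'}^+=\emptyset\qquad(I\neq I').$$
By Lemma~\ref{l:gate}, with positive probability every new bridge either lies in one of the sets $O_I^\pm$, or consists of a part in $O_I^-$ and a part in $O_I^+$ with a single common point. Adding these parts to $H^-$ and $H^+$ according to their signs gives a splitting along $E''$ with finite intersection. This proves \eqref{eq:goal}.
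\end{proof}

Consider a finite family of pairwise disjoint standard shells not containing the origin. For each shell $E$ of the family, independently given $W$, replace $g(E)$ by a sample from $\Pi(g(E),\cdot)$. Denote the new path by $\widetilde W$ and its range by $\widetilde\cR$.

\begin{lemma} \label{l:resample} $\widetilde W$ is a Brownian motion. Almost surely for every continuum $\widetilde\Gamma\subseteq\widetilde\cR$ there is a continuum $\Gamma\subseteq\cR$ which agrees with $\widetilde\Gamma$ outside the shells of the family and meets the same shells as $\widetilde\Gamma$.
\end{lemma}

\begin{proof} Condition on the parts of $W$ outside the visits to the shells, each part being parametrized from time $0$. By the strong Markov property the visits become independent, and each has law $\mu$ conditioned on its two endpoints. The outline determines the endpoints, so $\Pi$ preserves these conditional laws for $\mu_*$-almost all endpoints. By \eqref{eq:dom} the law of $g(E)$ is absolutely continuous with respect to $\mu_*$. Therefore $\widetilde W$ has the law of $W$, and almost surely all outlines are unchanged.

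Let $H$ be the closed set traced at the times outside the interiors of the cores. It is the same for $W$ and $\widetilde W$. For the range $v$ of a visit of $W$ let $\widetilde v$ be the range of the corresponding visit of $\widetilde W$. Define
$$\Gamma=(\widetilde\Gamma\cap H)\cup\bigcup\{v:\widetilde v\cap\widetilde\Gamma\neq\emptyset\}.$$
We only need to check that this compact set is connected.

Let $f\colon\Gamma\to\{0,1\}$ be continuous. It has a constant value $f(v)$ on each visit $v$ in the union. If $v,w$ are such visits and $\widetilde v\cap\widetilde w\neq\emptyset$, then $v\cap w\neq\emptyset$ because the outlines agree, so $f(v)=f(w)$. Next let $z\in\widetilde\Gamma\cap H\cap\widetilde v$, where $v$ is a visit to $E$. Then $z$ lies on the unchanged part of a visit $w$ to $E$. Indeed, if $z\notin E'$ then we can take $w=v$, and if $z\in E'$ then we use that all the time spent in $E'$ belongs to visits. Thus $f(z)=f(w)=f(v)$.

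Consequently we can define $\widetilde f$ on $\widetilde\Gamma$ to be $f$ on $\widetilde\Gamma\cap H$ and $f(v)$ on $\widetilde\Gamma\cap\widetilde v$. These finitely many closed sets cover $\widetilde\Gamma$, so $\widetilde f$ is continuous. Hence $\widetilde f$ is constant, and so is $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:obst}] Let $r$ be small. Only the at most $Cr^{-3}$ grid points in $B(x,b+2\delta)$ matter. We select them in two rounds: first we \emph{mark} each of them with probability $r^{\eta/2}$, and then we select each marked point with probability $r^{\eta/2}$.

Let $k=\lceil12/\eta\rceil$. The probability that some ball of radius $r^{1-\eta/12}$ centered at one of these grid points contains more than $k$ marked points is at most $Cr^{-3}(Cr^{\eta/4})^{k+1}$, which tends to $0$. Condition on the marks, and assume that there is no such ball.

Put $\Lambda=r^{-\eta/(48k)}$. Start from the balls $B(z,r)$ around the marked points. As long as there are two balls whose concentric $\Lambda$-fold enlargements intersect, replace them by the $3\Lambda$-fold enlargement of the larger one, which contains both. A ball made from $j$ marked points has radius at most $(3\Lambda)^{j-1}r$. The first ball made from more than $k$ points would be made from at most $2k$, so its radius would be at most $(3\Lambda)^{2k}r\leq r^{1-\eta/12}$, contrary to our assumption. We thus end up with balls $B_i=B(x_i,r_i)$, each made from at most $k$ marked points, such that the balls $B(x_i,\Lambda r_i)$ are pairwise disjoint and have diameter less than $\delta$.

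Let $J=\lfloor\log_{64}\Lambda\rfloor$, and let $\mathcal{E}_i$ consist of those shells $E_j(x_i,r_i)$ with $1\leq j\leq J$ which miss the origin. All these shells are disjoint from each other and from all the balls $B_i$. Choose $q=q(\eta)$ so that $q^J\leq r^4$ for small $r$, and apply Lemma~\ref{l:scale} to $Z=1/\sigma$, which is allowed by Lemma~\ref{l:positive}. We obtain a $t=t(\eta)$ such that with probability at least $1-Cr$
\begin{equation} \label{eq:good} \textrm{every } \mathcal{E}_i \textrm{ has a member } E \textrm{ with } \sigma(g(E))\geq1/t. \end{equation}

Construct $\widetilde W$ by resampling in all shells of $\bigcup_i\mathcal{E}_i$. Let $\widetilde I$ be the set of those $i$ for which $\cut(\widetilde\cR,E'')<\infty$ for some $E\in\mathcal{E}_i$. Let $I$ be the set of those $i$ for which one of the marked points making up $B_i$ is selected. Condition also on $W$, and assume \eqref{eq:good}. The events $\{i\in\widetilde I\}$ are independent and have probability at least $1/t$. The events $\{i\in I\}$ are independent and have probability at most $kr^{\eta/2}\leq1/t$. So we can couple the resampling with the second round of the selection in such a way that $I\subseteq\widetilde I$.

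Suppose that $\cut(\widetilde\cR,A)=\infty$. By Lemma~\ref{l:glue} some continuum $\widetilde\Gamma\subseteq\widetilde\cR\cap A$ crosses $A$ and misses $B_i$ for all $i\in\widetilde I$. The continuum $\Gamma\subseteq\cR$ given by Lemma~\ref{l:resample} also misses these balls, and its Hausdorff distance from $\widetilde\Gamma$ is less than $\delta$. As $I\subseteq\widetilde I$, it shows that $\mathcal{C}_r$ occurs. Hence
$$\PP(\cut(\cR,A)=\infty)=\PP(\cut(\widetilde\cR,A)=\infty)\leq\PP(\mathcal{C}_r)+o(1),$$
as claimed.
\end{proof}

\section{Percolation on the range of the random walk} \label{s:walk}

\begin{notation} \label{n:pieces} For a large integer $N$ let
$$\lambda=\log N,\qquad \ell=2\lambda^2,\qquad m=\lfloor N^{1/10}\rfloor,\qquad n=N^2.$$
The \emph{pieces} of the walk are the sets $P_i=\{S_t:(i-1)m\leq t\leq im\}$, where $1\leq i\leq n$. We say that $P_i$ \emph{starts} at $S_{(i-1)m}$. For $X,Y\subseteq\Z^3$ an \emph{$\ell$-chain from $X$ to $Y$} is a sequence of pieces in which the first starts in $X$, the last starts in $Y$, and consecutive pieces are at distance at most $\ell$.
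\end{notation}

This section is devoted to the next theorem.

\begin{theorem} \label{t:chain} There is an absolute constant $\eta\in(0,1)$ with the following property. Fix $\delta>0$, and for each $N$ let $X,Y\subseteq\Z^3$ satisfy $\dist(X,Y)\geq\delta N$. Delete each piece independently with probability $N^{-2\eta}$. Then the probability that the remaining pieces contain an $\ell$-chain from $X$ to $Y$ tends to $0$ as $N\to\infty$.
\end{theorem}

We first treat connections without jumps, and then we show that jumps of length $\ell$ can be traded for additional deletions.

\subsection{Deleting steps}

\begin{theorem} \label{t:steps} Let $M\geq1$, $D\geq2$ and $\varepsilon\in(0,1)$. Delete each of the first $M$ steps of $S$ independently with probability $\varepsilon$. The probability that the graph formed by the remaining steps has a component of diameter at least $D$ is at most
$$CM^3\exp\left(-c\,\varepsilon^4D/\log D\right).$$
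\end{theorem}

Let $V=\{-M,\dots,M\}^3$, let $\mathcal{E}$ be the set of lattice edges inside $V$, and let $p=1/6$. Let $P$ be the transition matrix of the walk restricted to $V$, and put $\kappa=(I-P)\mathbf{1}$. Thus $\kappa_x$ is the probability of leaving $V$ from $x$ in one step. The \emph{Gaussian free field} $\varphi\in\R^V$ has density $\mathcal{Z}^{-1}\exp(-\frac12\langle\varphi,(I-P)\varphi\rangle)$, where $\mathcal{Z}$ is a normalizing constant. Given $\varphi$, let $\omega_{xy}$ $(xy\in\mathcal{E})$ be independent Poisson variables with means $2p(\varphi_x\varphi_y)_+$. Set $F(\varphi)=\varphi_0\langle\kappa,\varphi\rangle$.

Run $S$ until it leaves $V$, and attach to its positions $S_k$ independent exponential holding times $\xi_k$ of mean $1$. Let $L_x$ be the total holding time at $x\in V$, and let $T_e$ be the number of traversals of $e\in\mathcal{E}$.

The next two lemmas are versions of known results, and we prove them in the form we need. The first combines the random walk representation of the free field \cite{BFS,LJ} with the coupling of Lupu and Werner \cite{LW}. The second is a form of the capacity bound for clusters of the free field on the metric graph, see Ding and Wirth \cite{DW} and Drewitz, Pr\'evost and Rodriguez \cite{DPR}.

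\begin{lemma} \label{l:iso} On an extension of the probability space there are random vectors $\alpha\in(0,\infty)^V$ and $w\in\N^{\mathcal{E}}$ such that $\alpha_x^2/2\geq L_x$ and $w_e\geq T_e$ for all $x$ and $e$, and every bounded measurable $f$ satisfies
$$\EE f(\alpha,w)=\EE\left[F(\varphi)f(|\varphi|,\omega)\right].$$
\end{lemma}

\begin{proof} For $v\in[0,\infty)^V$ and $z\in[0,1]^{\mathcal{E}}$ let $Q=I+\operatorname{diag}(v)-P_z$, where $P_z$ has the entry $pz_{xy}$ for $xy\in\mathcal{E}$ and $0$ elsewhere. The matrix $Q$ is positive definite. Summing over the paths of the walk gives
\begin{equation} \label{eq:transform} \EE\Bigl[e^{-\langle v,L\rangle}\prod_ez_e^{T_e}\Bigr]=(Q^{-1}\kappa)_0=\frac{\int F(\psi)e^{-\langle\psi,Q\psi\rangle/2}\,d\psi}{\int e^{-\langle\psi,Q\psi\rangle/2}\,d\psi}. \end{equation}
For $H=1$ and for $H=F$ let $\pi_H$ be the measure on pairs $(\alpha,j)\in(0,\infty)^V\times\N^{\mathcal{E}}$ with density
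$$\mathcal{Z}^{-1}e^{-|\alpha|^2/2}\sum_{\psi\colon|\psi_x|=\alpha_x\ \forall x}H(\psi)\prod_{xy\in\mathcal{E}}\frac{(p\psi_x\psi_y)^{j_{xy}}}{j_{xy}!}.$$
This is non-negative, because the sum of a monomial over all choices of signs is non-negative. Moreover,
$$\int e^{-\langle v,\alpha^2/2\rangle}\prod_ez_e^{j_e}\,d\pi_H=\mathcal{Z}^{-1}\int H(\psi)e^{-\langle\psi,Q\psi\rangle/2}\,d\psi.$$
Taking $v=0$ and $z=\mathbf{1}$ shows that $\pi_1$ and $\pi_F$ are probability measures. Let $(\alpha',j')$ have law $\pi_1$ and be independent of the walk and the holding times. Define $\alpha^2/2=L+(\alpha')^2/2$ and $j=T+j'$. By \eqref{eq:transform} the pair $(\alpha,j)$ has law $\pi_F$.

Now obtain $w_{xy}$ by adding to $j_{xy}$ a conditionally independent Poisson variable of mean $p\alpha_x\alpha_y$. By the binomial theorem the density of $(\alpha,w)$ is that of $\pi_F$ with the factor of the edge $xy$ replaced by
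$$e^{-p|\psi_x\psi_y|}\frac{(p\psi_x\psi_y+p|\psi_x\psi_y|)^{w_{xy}}}{w_{xy}!}=e^{p\psi_x\psi_y}\cdot e^{-2p(\psi_x\psi_y)_+}\frac{(2p(\psi_x\psi_y)_+)^{w_{xy}}}{w_{xy}!}.$$
The factors $e^{p\psi_x\psi_y}$ complete the density of $\varphi$, and the rest is the conditional law of $\omega$.
\end{proof}

\begin{lemma} \label{l:level} Let $h,u>0$. Given $\varphi$, open each edge $xy\in\mathcal{E}$ independently with probability $1-\exp(-2p(\varphi_x-h)_+(\varphi_y-h)_+)$. The probability that some open component $K$ satisfies $\#K\geq2$ and $\capa K\geq u$ is at most $\#V\cdot e^{-h^2u/2}$.
\end{lemma}

\begin{proof} For $K\subseteq V$ with $\#K\geq2$ and for $h\geq0$ let $q_h(K)$ be the probability that $K$ is an open component. Since $\sum_Kq_0(K)\leq\#V$, it suffices to prove that
\begin{equation} \label{eq:shift} q_h(K)\leq e^{-h^2\capa K/2}\,q_0(K). \end{equation}
The substitution $\psi=\varphi-h$ gives
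$$q_h(K)=\frac{e^{-h^2\langle\kappa,\mathbf1\rangle/2}}{\mathcal{Z}}\int f(\psi|_K)\,e^{-\langle\psi,(I-P)\psi\rangle/2-h\langle\kappa,\psi\rangle}\prod_{\substack{xy\in\mathcal{E}\\ x\in K,\,y\notin K}}e^{-2p\psi_x(\psi_y)_+}\,d\psi.$$
Here $f$ is the conditional probability that the open edges inside $K$ connect $K$. It does not depend on $h$, and it vanishes unless $\psi>0$ on $K$.

Fix positive values of $\psi$ on $K$. Dropping their contribution to $h\langle\kappa,\psi\rangle$ increases the integrand. Let $\chi$, $P'$ and $\kappa'$ be the restrictions of $\psi$, $P$ and $\kappa$ to $V\setminus K$. As $\psi_y-2(\psi_y)_+=-|\psi_y|$, the integral over $\chi$ is
$$\int\exp\Bigl(-\sum_{y\in V\setminus K}b_y|\chi_y|\Bigr)e^{-\langle\chi,(I-P')\chi\rangle/2-h\langle\kappa',\chi\rangle}\,d\chi,\qquad b_y=p\sum_{x\in K,\,xy\in\mathcal{E}}\psi_x\geq0.$$
We complete the square and apply Theorem~\ref{t:Anderson}. It follows that this integral is at most $\exp(\frac12h^2\langle\kappa',(I-P')^{-1}\kappa'\rangle)$ times its value at $h=0$. The $y$th coordinate of $(I-P')^{-1}\kappa'$ is the probability that the walk from $y$ leaves $V$ before hitting $K$. Therefore, by time reversal,
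\begin{align*} \langle\kappa,\mathbf1\rangle-\langle\kappa',(I-P')^{-1}\kappa'\rangle&=\sum_{y\in V}\kappa_y\,\PP_y(S \textrm{ hits } K \textrm{ before leaving } V)\\
&=\sum_{x\in K}\PP_x(S \textrm{ leaves } V \textrm{ before returning to } K)\geq\capa K. \end{align*}
This yields \eqref{eq:shift}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:steps}] Let $h=\varepsilon^2/16$, and take $(\alpha,w)$ from Lemma~\ref{l:iso}. Replace each $e\in\mathcal{E}$ by $w_e$ parallel edges. Give these edges independent uniform labels from $[0,1]$, and \emph{keep} an edge between $x$ and $y$ if its label is at most $(1-h/\alpha_x)_+(1-h/\alpha_y)_+$. Let $\mathcal{D}$ be the event that the kept edges form a component of diameter at least $D$.

Suppose that we apply the same procedure to $(|\varphi|,\omega)$ instead. Given $\varphi$, the numbers of kept edges are then independent Poisson variables with means
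$$2p(\varphi_x-h)_+(\varphi_y-h)_++2p(-\varphi_x-h)_+(-\varphi_y-h)_+.$$
The sign of $\varphi$ is constant on each component. By \eqref{eq:capD} and Lemma~\ref{l:level}, applied to $\varphi$ and $-\varphi$, a component of diameter at least $D$ exists with probability at most $2\#V\exp(-ch^2D/\log D)$. The Gaussian variables $\varphi_0$ and $\langle\kappa,\varphi\rangle$ have variances at most $G(0,0)$ and $\langle\kappa,\mathbf1\rangle\leq\#V$, so $\EE F(\varphi)^2\leq C\#V$. Lemma~\ref{l:iso} and the Cauchy--Schwarz inequality give
$$\PP(\mathcal{D})\leq CM^3\exp\left(-c\,\varepsilon^4D/\log D\right).$$

The first $M$ steps of the walk are in $\mathcal{E}$. As $w\geq T$, we can assign distinct parallel edges to them before the labels are drawn. We may write $\xi_k=(\zeta_k^2+\bar\zeta_k^2)/2$ with independent standard normal variables $\zeta_k,\bar\zeta_k$. Then $\alpha_{S_k}\geq\max\{|\zeta_k|,|\bar\zeta_k|\}$, so the edge of the $k$th step is kept whenever its label is at most
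$$(1-h/|\bar\zeta_{k-1}|)_+\,(1-h/|\zeta_k|)_+.$$
These conditions are independent of each other and of $S$. Each fails with probability at most
$$2\,\EE\min\{1,h/|\zeta_1|\}\leq2\sqrt h\,\EE|\zeta_1|^{-1/2}\leq4\sqrt h=\varepsilon.$$
Thus the deletions can be coupled with the labels so that the edge of every remaining step is kept, and the probability in question is at most $\PP(\mathcal{D})$.
\end{proof}

\subsection{Removing the jumps}

A \emph{bridge} of length $t$ from $y$ to $z$ is the walk from $y$ conditioned on $S_t=z$, where $p_t(y,z)>0$. Its time reversal is a bridge from $z$ to $y$.

\begin{definition} Let $c_0>0$. A set $Q\subseteq\Z^3$ is \emph{hittable} (with exponent $c_0$) if the bridge of length $t$ from $y$ to $z$ misses $Q$ with probability at most $N^{-c_0}$ whenever
$$m^{1/9}\leq t\leq m,\qquad |y-z|\leq\lambda\sqrt t,\qquad \dist(\{y,z\},Q)\leq t^{1/4}.$$
\end{definition}

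The sets $\emptyset$ and $\Z^3$ are hittable, and so is every union of hittable sets. Estimates of the following kind go back to Lawler \cite{La}, see also \cite{SS}.

\begin{lemma} \label{l:hittable} There is an absolute constant $c_0>0$ such that for large $N$ each piece is hittable with probability at least $1-N^{-10}$.
\end{lemma}

\begin{proof} It is enough to consider $P_1$. By \eqref{eq:cap} there is an absolute constant $L\geq4$ with the following property. If $\rho\geq1$ and $Q\subseteq B(x,3\rho)$, then a walk started in $B(x,2\rho)$ hits $Q$ before leaving $U(x,L\rho)$ with probability at least $c\capa Q/\rho$. Indeed, it ever hits $Q$ with probability at least $c\capa Q/\rho$, while it does so after leaving $U(x,L\rho)$ with probability at most $C\capa Q/(L\rho)$.

Fix integers $t\in[m^{1/9},m]$ and $k\in[0,m]$. By time reversal we may assume that $k\leq m/2$. Put $\rho_j=L^jt^{1/4}$, and let $J$ be maximal with $\rho_{J+1}\leq t^{1/3}$, so $J\geq c\log N$. Let $\tau_j$ be the first time after $k$ at which the walk is outside $U(S_k,\rho_j)$. For a small constant $\theta>0$ let $v_j=\lfloor\theta\rho_j^2\rfloor$ and $Q_j=\{S_i:\tau_j\leq i\leq\tau_j+v_j\}$. Call $j\in\{1,\dots,J\}$ \emph{good} if
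$$\diam Q_j\leq\rho_j\quad\textrm{and}\quad\capa Q_j\geq\theta^{3/2}\rho_j.$$
This is decided by time $\tau_{j+1}$. Given the walk up to $\tau_j$, the first condition fails with probability at most $C\theta$ by Doob's inequality. The same holds for the second by \eqref{eq:cap} and Markov's inequality, because $\EE\sum_{i,i'\leq v}G(S_i,S_{i'})\leq Cv^{3/2}$. Hence fewer than $J/2$ indices are good with probability at most $2^J(C\theta)^{J/2}$. We fix $\theta$ so that this is at most $N^{-12}$. By \eqref{eq:tails} we also have $\PP(\tau_{J+1}>m)\leq N^{-12}$. So with probability at least $1-N^{-10}$, for all $t$ and $k$ there are at least $J/2$ good indices, and the corresponding sets $Q_j$ lie in $P_1$.

Fix such a piece $P_1$, and let $t,y,z$ be as in the definition of hittability. By reversal we may assume that $|y-S_k|\leq t^{1/4}$ for some $k\leq m$. Consider a new walk from $y$. For each good $j$ it has conditional probability at least $c\theta^{3/2}$ of hitting $Q_j$ between its exits from $U(S_k,\rho_j)$ and $U(S_k,\rho_{j+1})$. Let $u=\lfloor t^{3/4}\rfloor$. By \eqref{eq:tails} its first $u$ steps miss $P_1$ with probability at most
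$$(1-c\theta^{3/2})^{J/2}+C\exp(-ct^{1/12})\leq N^{-2c_0}$$
for a suitable absolute constant $c_0>0$.

The first $u$ steps of the bridge have density $p_{t-u}(x,z)/p_t(y,z)$ with respect to those of the walk, where $x$ is the position at time $u$. By \eqref{eq:lclt} this density is at most $2$ if $|x-y|\leq\lambda^2\sqrt u$. By \eqref{eq:tails} and \eqref{eq:lclt}, the other positions $x$ have total probability at most $C\exp(-c\lambda^4+C\lambda^2)$ under the bridge. Thus for large $N$ the bridge misses $P_1$ with probability at most $N^{-c_0}$.
\end{proof}

From now on $c_0$ is this constant. Call a path $(\beta_i)_{0\leq i\leq m}$ \emph{tame} if $|\beta_i-\beta_j|\leq\lambda|i-j|^{1/2}$ for all $i,j$. By \eqref{eq:tails} the path of a given piece is tame with probability at least $1-N^{-10}$ for large $N$. We say that a path is \emph{near} $Q$ at time $i$ if $\dist(\{\beta_i\},Q)\leq\ell$. In the next lemma it is important that the first error is a relative one, since $p_{\mathrm{near}}$ may be very small.

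\begin{lemma} \label{l:near} Let $N$ be large, let $Q_1,Q_2$ be hittable, and let $\beta$ be a bridge of length $m$. Let $p_{\mathrm{near}}$ be the probability that $\beta$ comes near both $Q_1$ and $Q_2$, and let $p_{\mathrm{hit}}$ be the probability that it hits both. Then
$$p_{\mathrm{hit}}\geq(1-4N^{-c_0})\,p_{\mathrm{near}}-\PP(\beta \textrm{ is not tame}).$$
\end{lemma}

\begin{proof} Let $\beta$ go from $y$ to $z$, and write $\zeta=N^{-c_0}$. Let $\mathcal{M}$ be the event that $\beta$ is tame, comes near both sets, and misses $Q_1$. By symmetry it suffices to show that $\PP(\mathcal{M})\leq2\zeta p_{\mathrm{near}}$.

Assume first that $\dist(\{y,z\},Q_1)>m^{1/12}$. Then a tame path can be near $Q_1$ only at times in $[m^{1/9},m-m^{1/9}]$. Let $\tau$ be the first time near $Q_1$ which is not earlier than the first time near $Q_2$, if there is one. The event
$$\left\{\tau\leq m-m^{1/9},\ |\beta_\tau-z|\leq\lambda\sqrt{m-\tau}\right\}$$
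is decided at time $\tau$ and has probability at most $p_{\mathrm{near}}$. Given this event, the rest of the bridge misses $Q_1$ with probability at most $\zeta$. On $\mathcal{M}$ this event occurs for $\beta$ or for its reversal, so $\PP(\mathcal{M})\leq2\zeta p_{\mathrm{near}}$.

In the remaining case we may assume by reversal that $\dist(\{z\},Q_1)\leq m^{1/12}$. If $\dist(\{z\},Q_2)\leq m^{1/4}$, then $\beta$ misses each of the two sets with probability at most $\zeta$. Hence $\PP(\mathcal{M})\leq\zeta$ and $p_{\mathrm{near}}\geq1/2$, and we are done. Otherwise let $\tau$ be the first time near $Q_2$. Then $\mathcal{M}$ is contained in the event
$$\mathcal{G}=\left\{\tau\leq m-m^{1/3},\ |\beta_\tau-z|\leq\lambda\sqrt{m-\tau}\right\}.$$
Given $\mathcal{G}$, the rest of the bridge misses $Q_1$ with probability at most $\zeta$, because its endpoint $z$ is close enough to $Q_1$. Thus $\PP(\mathcal{M})\leq\zeta\PP(\mathcal{G})$ and $p_{\mathrm{near}}\geq(1-\zeta)\PP(\mathcal{G})$, which finishes the proof.
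\end{proof}

We now exchange jumps for deletions one piece at a time, in the spirit of the comparison method of Aizenman and Grimmett \cite{AG}.

\begin{proof}[Proof of Theorem~\ref{t:chain}] Choose $\eta>0$ with $2\eta<\min\{c_0,1/10\}$, and put
$$s=N^{-2\eta},\qquad\varepsilon=N^{-1/5},\qquad s'=1-(1-\varepsilon)^m\leq N^{-1/10}.$$
For large $N$ we have $(1-s')(1-4N^{-c_0})\geq1-s$.

Let $u_1,\dots,u_n$ be independent uniform variables on $[0,1]$, independent of $S$. For $0\leq k\leq n$ we define model $k$ as follows. A piece $P_i$ with $i\leq k$ is \emph{present} if $u_i>s'$, and one with $i>k$ is present if $u_i>s$. Two present pieces $P_i,P_j$ are \emph{adjacent} if they intersect, or if $i,j>k$ and $\dist(P_i,P_j)\leq\ell$. Let $\mathcal{F}_k$ be the event that in model $k$ a sequence of adjacent present pieces leads from a piece starting in $X$ to a piece starting in $Y$. We have to show that $\PP(\mathcal{F}_0)\to0$.

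In model $n$ we may regard a piece as present if none of its steps is deleted in the sense of Theorem~\ref{t:steps}. That theorem, with $M=nm$ and $D=\delta N$, gives
$$\PP(\mathcal{F}_n)\leq CN^7\exp\bigl(-c\,\delta N^{1/5}/\log N\bigr)\to0.$$

Next we compare $\mathcal{F}_{k-1}$ and $\mathcal{F}_k$. Condition on all $u_i$ with $i\neq k$ and on all $S_t$ with $t\notin((k-1)m,km)$. Then the path of $P_k$ is a bridge. Presence and adjacency of the other pieces are determined, and they are the same in both models. Assume that all the other pieces are hittable. If they already connect $X$ to $Y$, then both events occur.

Otherwise define $Q_1=\Z^3$ if $P_k$ starts in $X$. If it does not, let $Q_1$ be the union of the present pieces that can be reached, without using $P_k$, from a present piece starting in $X$. Define $Q_2$ in the same way with $Y$. Both sets are hittable. The event $\mathcal{F}_{k-1}$ requires that $u_k>s$ and that the bridge comes near both sets. The event $\mathcal{F}_k$ occurs if $u_k>s'$ and the bridge hits both sets. By Lemma~\ref{l:near}
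$$(1-s)\,p_{\mathrm{near}}\leq(1-s')\,p_{\mathrm{hit}}+\PP(\textrm{the bridge is not tame}).$$
Taking expectations and using Lemma~\ref{l:hittable}, we get $\PP(\mathcal{F}_{k-1})\leq\PP(\mathcal{F}_k)+nN^{-10}$. Summation over $k$ gives $\PP(\mathcal{F}_0)\leq\PP(\mathcal{F}_n)+N^{-6}\to0$.
\end{proof}

\section{The proof of the Main Theorem} \label{s:main}

We first put together Theorems~\ref{t:obst} and~\ref{t:chain}.

\begin{theorem} \label{t:shell} For every shell $A$ we have $\cut(\cR,A)<\infty$ almost surely.
\end{theorem}

\begin{proof} Let $A=A(x,a,b)$ and $\delta=(b-a)/5$, and take $\eta$ from Theorem~\ref{t:chain}. We use Notation~\ref{n:pieces}, and we set
$$\rho=\lambda\sqrt m,\qquad r=10\rho/N.$$
By Theorem~\ref{t:obst} it is enough to show that $\PP(\mathcal{C}_r)\to0$ as $N\to\infty$.

By Theorem~\ref{t:KMT}, scaling, transience and \eqref{eq:tails}, we can couple $S$ and $W$ so that the following hold with probability tending to $1$:
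\begin{enumerate}[(i)]
\item $|S_{\lfloor t\rfloor}-NW(t/(3N^2))|\leq\lambda^2$ for all $t\in[0,nm]$;
\item $W$ does not visit $B(x,b+\delta)$ after time $m/3$;
\item the paths of all pieces are tame;
\item up to time $nm$ the walk spends at most $\lambda^2\rho^2$ steps in each ball $B(Nz,10\rho)$ with $z\in r\Z^3$.
\end{enumerate}
Condition on such a pair $S,W$.

Let $K_i$ be the image of $[(i-1)m/(3N^2),im/(3N^2)]$ under $W$, and let $z_i$ be a point of $r\Z^3$ nearest to $S_{(i-1)m}/N$. By (i) and (iii) the sets $K_i$ and $P_i/N$ lie within distance $(\rho+\lambda^2)/N\leq r/9$ of $S_{(i-1)m}/N$. As $\sqrt3/2+1/9<1$, they are contained in $B(z_i,r)$. By (iv) at most $\lambda^2\rho^2/m=\lambda^4$ indices $i$ share the same point $z_i$. Since $\lambda^4N^{-2\eta}\leq r^\eta$ for large $N$, we can couple the deletions of Theorem~\ref{t:chain} with the selection of Definition~\ref{d:obst} so that $z_i$ is selected whenever $P_i$ is deleted.

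Suppose that $\mathcal{C}_r$ occurs, with the continuum $\Gamma$. By (ii) the compact sets $K_i$ cover $\Gamma$. As $\Gamma$ is connected, the intersection graph of those $K_i$ which meet $\Gamma$ is connected. None of them lies in an obstacle, so the corresponding pieces $P_i$ are not deleted. If $K_i\cap K_j\neq\emptyset$ then $\dist(P_i,P_j)\leq\ell$ by (i). Since $\Gamma$ crosses $A(x,a+\delta,b-\delta)$, we obtain an $\ell$-chain of remaining pieces from
$$X=\Z^3\cap B(Nx,N(a+2\delta))\quad\textrm{to}\quad Y=\Z^3\setminus U(Nx,N(b-2\delta)).$$
Here $\dist(X,Y)\geq\delta N$, so Theorem~\ref{t:chain} yields $\PP(\mathcal{C}_r)\to0$.
\end{proof}

\begin{theorem}[Main Theorem] \label{t:main} Let $W$ be a Brownian motion in $\R^3$. Almost surely
\begin{enumerate}[(i)]
\item $W[0,\infty)$ is rim-finite, and hence $W[0,1]$ is a regular curve,
\item $\nu(W[0,1],\varepsilon)<\infty$ for every $\varepsilon>0$,
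\item $\dim_{tH}W[0,1]=\dim_{tH}W[0,\infty)=1$.
\end{enumerate}
\end{theorem}

\begin{proof} By Theorem~\ref{t:shell}, almost surely $\cR$ has a splitting $K^-,K^+$ with finite intersection along every shell $A(x,a,b)$ with rational parameters. The set $\cR\setminus K^+$ is relatively open, contains $\cR\cap B(x,a)$, and is contained in $U(x,b)$. Its relative boundary lies in $K^-\cap K^+$. These sets form a basis of $\cR$, and rim-finiteness passes to subspaces, so (i) holds.

For (ii) cover $W[0,1]$ by finitely many of these sets of diameter at most $\varepsilon$, and remove their boundaries. Finally, (i) gives the upper bound in (iii). The lower bound follows from \eqref{eq:dims}, since a connected set with more than one point has positive topological dimension.
\end{proof}

\begin{corollary} \label{c:main} Almost surely $K=W[0,1]$ has the following properties.
\begin{enumerate}[(i)]
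\item $\dim_{t^nH}K=1$ for all $n\geq 1$, and all non-empty level sets of the generic continuous function $f\colon K\to\R$ have Hausdorff dimension $0$.
\item For every $\varepsilon>0$, every family of pairwise disjoint connected subsets of $K$ of diameter greater than $\varepsilon$ is finite. Thus $K$ contains no homeomorphic copy of the Sierpi\'nski carpet or of the Menger sponge.
\end{enumerate}
\end{corollary}

\begin{proof} Part (i) follows from the Main Theorem, \eqref{eq:dims} and Theorem~\ref{t:fibers}. A family as in (ii) has at most $\nu(K,\varepsilon)$ members. The carpet and the sponge contain the product of a Cantor set and $[0,1]$. Every homeomorphic image of this product contains infinitely many disjoint arcs whose diameters are bounded away from $0$.
\end{proof}

\section{Strengthening of the Main Theorem} \label{s:end}

\subsection{Several paths and the size of a minimal cut}

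\begin{theorem} \label{t:union} Let $W_1,\dots,W_k$ be independent Brownian motions in $\R^3$ with arbitrary starting points, and let $K=\bigcup_iW_i[0,\infty)$. If a shell $A$ contains none of the starting points, then $\cut(K,A)<\infty$ almost surely. Consequently, $K$ is almost surely rim-finite.
\end{theorem}

\begin{proof} Let $0<\tau<T$ be rational. The joint law of the paths $W_i|_{[\tau,T]}$ is equivalent to that of the shifted paths $W|_{[iT+\tau,(i+1)T]}$, where $1\leq i\leq k$. Indeed, the increments have the same law, and given the increments the $k$ initial points have a positive joint density in both cases. By Theorem~\ref{t:shell} and Fact~\ref{f:cut} we have $\cut(\bigcup_iW_i[\tau,T],A)<\infty$ almost surely. Almost surely $K\cap A\subseteq\bigcup_iW_i[\tau,T]$ for some such $\tau$ and $T$, which proves the first statement. The second follows as in the Main Theorem, using the rational shells that miss the starting points.
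\end{proof}

\begin{theorem} \label{t:moments} For every $k\geq1$ we have $\sup_{x\in\R^3}\EE\left[\cut(\cR,A(x,1,2))^k\right]<\infty$.
\end{theorem}

\begin{proof} By Theorem~\ref{t:union} the function $Z(g)=\cut g$ is finite $\mu_*$-almost everywhere. Let $q\in(0,1)$, and take $t$ from Lemma~\ref{l:scale}. For $J\geq4$ put $\rho=64^{-J}/4$, and cover the sphere $\partial B(x,3/2)$ by at most $C64^{2J}$ balls $B(y,\rho)$. With probability at least $1-C64^{2J}q^J$, for each of them there is a $j\leq J$ such that $E=E_j(y,\rho)$ satisfies $\cut(\cR,E'')\leq t$. These shells have diameter at most $1/2$, so Lemma~\ref{l:glue} gives
$$\PP\left(\cut(\cR,A(x,1,2))>Ct\,64^{2J}\right)\leq C64^{2J}q^J.$$
As $q$ can be arbitrarily small, the theorem follows.
\end{proof}

\subsection{The number of points to be removed}

\begin{theorem} \label{t:count} There is a constant $\gamma\in(0,\infty)$ such that almost surely and in $L^1$
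$$\lim_{\varepsilon\to 0}\varepsilon^2\,\nu(W[0,1],\varepsilon)=\gamma.$$
\end{theorem}

\begin{proof} For a positive integer $T$ let $K=W[0,T]$, $X_T=\nu(K,4)$ and $f(T)=\EE X_T/T$. For $z\in\Z^3$ let $F_z=K^-\cap K^+$ for an optimal splitting of $K$ along $A(z,1,2)$. By Fact~\ref{f:cut}
\begin{equation} \label{eq:small} \textrm{every connected subset of } K\setminus F_z \textrm{ meeting } B(z,1) \textrm{ has diameter at most } 4. \end{equation}
The balls $B(z,1)$ cover $\R^3$, so $X_T\leq\sum_z\#F_z$. The strong Markov property and Theorem~\ref{t:moments} give $\EE(\#F_z)^2\leq C\,\PP(K\cap B(z,2)\neq\emptyset)$. This probability is at most $Ce^{-c|z|^2/T}$. Dividing time into unit intervals, we see that its sum over $z$ is at most $CT$. Therefore
\begin{equation} \label{eq:L2} \sum_z\EE(\#F_z)^2\leq CT\qquad\textrm{and}\qquad\|X_T\|_2\leq\sum_z\|\#F_z\|_2\leq CT^{3/2}. \end{equation}

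Let $T=k\tau$ with positive integers $k,\tau$. Put $K_i=W[(i-1)\tau,i\tau]$ and $X^{(i)}=\nu(K_i,4)$. The $X^{(i)}$ are independent copies of $X_\tau$. Let $Y$ be the set of those $z\in\Z^3$ for which $B(z,1)$ meets at least two of the sets $K_1,\dots,K_k$, and let $F^*=\bigcup_{z\in Y}F_z$ and $B^*=\bigcup_{z\in Y}B(z,1)$. We claim that
\begin{equation} \label{eq:additive} \Bigl|X_T-\sum_{i=1}^kX^{(i)}\Bigr|\leq4\#F^*. \end{equation}
First remove from $K$ the set $F^*$ together with an optimal set for each $K_i$. A component of the rest which meets $B^*$ has diameter at most $4$ by \eqref{eq:small}. Any other component lies in a single $K_i$, because these compact sets are pairwise disjoint outside $B^*$. Thus $X_T\leq\sum_iX^{(i)}+\#F^*$. Conversely, let $F$ be optimal for $K$. By \eqref{eq:small}, the removal of $(F\setminus B^*)\cup F^*$ breaks each $K_i$ into components of diameter at most $4$. A point of $F\setminus B^*$ lies in only one $K_i$. Any point lies in at most four of them, as there are no triple points. This proves \eqref{eq:additive}.

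For $u\geq1$, the expected number of balls $B(z,1)$ meeting both $W[0,1]$ and $W[u,\infty)$ is at most $Cu^{-1/2}$. Indeed, $W[0,1]$ meets at most $C$ of the balls in expectation. Given $W|_{[0,1]}$, each ball is visited after time $u$ with probability at most $Cu^{-1/2}$. If $z\in Y$, then for some $i$ the ball $B(z,1)$ is visited during a unit subinterval of $[(i-1)\tau,i\tau]$ and also during $[i\tau,\infty)$. Hence $\EE\#Y\leq Ck\sum_{u=1}^\tau u^{-1/2}\leq Ck\tau^{1/2}$. By \eqref{eq:L2} and the Cauchy--Schwarz inequality
\begin{equation} \label{eq:Fstar} \EE\#F^*\leq(\EE\#Y)^{1/2}\Bigl(\sum_z\EE(\#F_z)^2\Bigr)^{1/2}\leq Ck\tau^{3/4}. \end{equation}

Now \eqref{eq:additive} yields $|f(k\tau)-f(\tau)|\leq C\tau^{-1/4}$ for all $k$ and $\tau$. Exchanging the roles of $k$ and $\tau$, we see that $f$ is a Cauchy sequence, and its limit $\gamma_0$ satisfies $|f(\tau)-\gamma_0|\leq C\tau^{-1/4}$. The intersection of an optimal set for $K$ with $K_i$ is admissible for $K_i$, so $4X_T\geq\sum_iX^{(i)}$. With $\tau=1$ this gives $4\gamma_0\geq f(1)\geq\PP(\diam W[0,1]>4)>0$.

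Finally, take $k=\tau^2$. By independence and \eqref{eq:L2}, the standard deviation of $\sum_iX^{(i)}$ is at most $C\tau^{5/2}$. Together with \eqref{eq:additive} and \eqref{eq:Fstar} this shows that $\EE|X_{\tau^3}/\tau^3-\gamma_0|\leq C\tau^{-1/4}$. Let $\varepsilon_\tau=4\tau^{-3/2}$ and $\gamma=16\gamma_0$. By Brownian scaling $\nu(W[0,1],\varepsilon_\tau)$ has the law of $X_{\tau^3}$, so
$$\EE\left|\varepsilon_\tau^2\,\nu(W[0,1],\varepsilon_\tau)-\gamma\right|\leq C\tau^{-1/4}.$$
The right hand side is summable along $\tau=j^8$, which gives convergence almost surely and in $L^1$ along this sequence. The ratios of the consecutive values of $\varepsilon_{j^8}$ tend to $1$, and $\nu(W[0,1],\varepsilon)$ is monotone in $\varepsilon$. The theorem follows.
\end{proof}

The comparison with the free field in Section~\ref{s:walk} uses the reversibility and the Markov property of the walk in an essential way. We do not know what happens for processes without this structure, whose paths may be much more densely entangled.

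\begin{question} For which $d\geq3$ and $H\in(1/d,2/d)$ is the range of the $d$-dimensional fractional Brownian motion of Hurst index $H$ on $[0,1]$ almost surely a regular curve? What is its topological Hausdorff dimension?
\end{question}

\end{document}
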